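# Global weak solutions for compressible power-law fluids and for arbitrary anisotropic viscosity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct global weak solutions, for all finite-energy data, of the barotropic compressible Navier–Stokes equations with a monotone viscous stress of power growth, in dimensions two and three. The exponents are those known for the steady problem. For linear stresses we allow arbitrary anisotropy and every adiabatic exponent $\gamma>d/2$. The main step is a monotonicity inequality on almost every time slice. It is proved without an energy identity for the limit.

## 1. Introduction

Let $\Omega\subset\mathbb R^d$, $d\in\{2,3\}$, be a bounded Lipschitz domain, let $T<\infty$, and put $Q=(0,T)\times\Omega$. We study
$$
\partial_t\rho+\operatorname{div}(\rho u)=0,\qquad
\partial_t(\rho u)+\operatorname{div}(\rho u\otimes u)+\nabla\rho^\gamma=\operatorname{div}S(\nabla u),\qquad u|_{\partial\Omega}=0. \tag{1}
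$$
The map $S:\mathbb R^{d\times d}\to\mathbb R^{d\times d}$ is continuous, $S(0)=0$, and
$$
(S(A)-S(B)):(A-B)\ge0,\qquad |S(A)|\le C(1+|A|^{r-1}),\qquad S(A):A\ge c|A^\circ|^r-C. \tag{S}
$$
Here $c>0$ and $A^\circ$ is the trace-free symmetric part of $A$. The main example is the power law $\mu|Du|^{r-2}Du+\lambda|\operatorname{div}u|^{r-2}(\operatorname{div}u)I$, where $Du$ is the symmetric gradient, $\mu>0$ and $\lambda\ge0$.

Put $m=\rho u$, $P(\rho)=\rho^\gamma/(\gamma-1)$ and $E=\frac12\rho|u|^2+P(\rho)$. The data satisfy $\rho_0\ge0$ and $E_0=\int(\frac12\rho_0|u_0|^2+P(\rho_0))<\infty$. Vacuum is allowed. Let $\mathscr R$ be the set of $b\in C^1([0,\infty))$ for which $b(z)-zb'(z)$ is bounded.

A **weak solution** is a pair with $0\le\rho\in C_w([0,T];L^\gamma)$, $m\in C_w([0,T];L^{2\gamma/(\gamma+1)})$ and $u\in L^r(0,T;W_0^{1,r})$ such that:

- the momentum equation holds in distributions, and $m(0)=\rho_0u_0$;
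- $\int E(t)+\int_0^t\!\int S(\nabla u):\nabla u\le E_0$ for a.e. $t$;
- for all $b\in\mathscr R$, with test functions in $C^1(\bar\Omega)$ and initial value $b(\rho_0)$,
$$
\partial_tb(\rho)+\operatorname{div}(b(\rho)u)=(b(\rho)-\rho b'(\rho))\operatorname{div}u. \tag{2}
$$

**Theorem 1.** *Assume (S), and either $r\ge d$ and $\gamma>1$, or*
$$
\frac{3d}{d+2}<r<d\quad\text{and}\quad\gamma>\frac{d(r-1)}{(d+2)r-3d}.
$$
*Then (1) has a weak solution for all finite-energy data.*

**Theorem 2.** *Let $S$ be linear and satisfy (S) with $r=2$. If $\gamma>d/2$, then (1) has a weak solution for all finite-energy data.*

### Previous results

**Nonlinear stress.** Weak solutions in several dimensions were constructed by Mamontov [15] for stresses of exponential growth. Feireisl, Liao and Málek [10] treated a singular law that forces $\operatorname{div}u$ to be bounded. Basarić [2] treated particular stresses with linear pressure.

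For general stresses, Abbatiello, Feireisl and Novotný [1] constructed dissipative solutions, which satisfy the momentum equation up to a defect measure. The recent preprint [17] obtains renormalized dissipative solutions and makes the defect arbitrarily small.

Zhikov and Pastukhova [16] proposed an existence proof for power laws, but it has a gap; see [7, 10]. Bresch, Burtea and Szlenk [5] treated one dimension. Burtea and Szlenk [7] solved the *steady* problem for exactly the exponents of Theorem 1, under a strong monotonicity assumption. They list the unsteady problem as open. To my knowledge it was open for every pair $(r,\gamma)$ with $r\ne2$ and $\gamma>1$.

**Linear stress.** For isotropic viscosity, the theory of Lions [13] and Feireisl, Novotný and Petzeltová [12] covers $\gamma>d/2$. Recent preprints lower this threshold in dimension three; see [14].

For anisotropic viscosity and large data, the best result was that of Bresch and Jabin [6] on the torus. It requires small anisotropy and, when $d=3$, $\gamma>2+\sqrt{10}/2$. Bresch and Burtea [4] allowed arbitrary anisotropy for the system without inertia.

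Theorem 1 settles the unsteady power-law problem in the range of the steady theory. Theorem 2 gives large-data existence with no restriction on the anisotropy. We do not claim that the exponents are optimal.

### Method

The organizing idea comes from Berselli, Kaltenbach and Růžička [3]. They identify a nonlinear weak limit one time slice at a time, using weak convergence at fixed times, so that only properties of the steady operator are needed. They reach the slices through an integration-by-parts formula in time.

That formula is unavailable here, because $u$ is not an admissible test function in the limit. Instead we freeze a Lipschitz truncation of $u(t_0)$ on a short interval, whose length is tied to a truncation level for the pressure. This shows that at almost every time the pressure has the integrability known for the steady problem. It also gives a lower bound for the derivative of the local energy. The result is the slice inequality, Proposition 9.

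Comparing energies to control $(\overline{\rho^\gamma})^{1/\gamma}$ is an idea from [4, 7, 16]. Lemmas 5 and 6 are variants of Lions' effective flux identity and Feireisl's oscillation bound [12, 13]. Our approximation is inspired by the bounded-divergence model of [10].

## 2. Exponents and tools

Primes on exponents denote conjugates. We write $\|\cdot\|_j$ and $\|\cdot\|_{1,j}$ for the norms of $L^j(\Omega)$ and $W^{1,j}(\Omega)$. Also $\langle f\rangle$ is the mean over $\Omega$, $f_-=\max(-f,0)$, and $D_t=\partial_t+u\cdot\nabla$.

The hypothesis of Theorem 1 allows us to fix a finite $q$, and then $\kappa$, with
$$
q\ge r,\qquad q>2r'\gamma',\qquad \frac1q>\frac1r-\frac1d,\qquad \kappa=1+\frac q{r'}. \tag{3}
$$
For $d=2$, Theorem 2 is contained in Theorem 1. For Theorem 2 with $d=3$, we fix instead
$$
2\gamma'<q<6,\qquad \kappa>1+2\gamma',\qquad \frac1\kappa+\frac1q\le\frac1{2\gamma'}. \tag{4}
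$$
In both cases $\kappa>3$, $\kappa\ge r$, $\kappa>r'$, and $W^{1,r}\Subset L^q\subset L^{2\gamma'}$. Put $s=\kappa'$ and $\theta=s-1$. Then $\theta<1/(2\gamma')$.

We use the following standard facts.

**(T1) Korn's inequality.** $\|\nabla v\|_r\le C\|(\nabla v)^\circ\|_r$ on $W^{1,r}_0$. This follows by zero extension and Calderón–Zygmund theory.

**(T2) The Bogovskii operator** [11, Theorem 10.11]. There is a linear operator $\mathcal B$, bounded from $L^j$ to $W_0^{1,j}$ for $1<j<\infty$, with $\operatorname{div}\mathcal Bf=f-\langle f\rangle$. Moreover $\|\mathcal B\operatorname{div}g\|_j\le C\|g\|_j$, where $\operatorname{div}g$ is the functional $\phi\mapsto-\int g\cdot\nabla\phi$ on $W^{1,j'}(\Omega)$.

**(T3) Renormalization** [9]. Let $f\in L^\infty(Q)$, $u\in L^rW_0^{1,r}$ and $g\in L^1(Q)$. Suppose $\partial_tf+\operatorname{div}(fu)=g$ in the sense of (2), with initial value $f_0$. Then for $B\in C^1$, with initial value $B(f_0)$,
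$$\partial_tB(f)+\operatorname{div}(B(f)u)=(B(f)-fB'(f))\operatorname{div}u+B'(f)g.$$

**(T4) Lipschitz truncation** [8]. For $v\in W_0^{1,r}$ and $0<h\le1$ there is $w\in W_0^{1,\infty}$ with
$$
|w|+|\nabla w|\le C/h,\qquad \|w\|_{1,r}\le C\|v\|_{1,r},\qquad |\{w\ne v\}|\le Ch^r\|v\|_{1,r}^r.
$$
Moreover $w\to v$ in $W^{1,r}$ as $h\to0$.

**(T5) Products.** Suppose $f_n\to f$ in $C_w([0,T];L^{j'})$, $v_n\rightharpoonup v$ in $L^rW^{1,r}$, and $W^{1,r}\Subset L^j$. Then $\iint\zeta\phi f_nv_n\to\iint\zeta\phi fv$ for $\zeta\in L^\infty(0,T)$ and $\phi\in C^1(\bar\Omega)$. Indeed, $f_n\to f$ uniformly in time in $(W^{1,r})^*$.

**Smoothing.** There are linear maps $J_\eta:W_0^{1,\kappa}\to C_c^\infty(\Omega)$, converging strongly to the identity in $L^j$ and $W_0^{1,j}$ for $j<\infty$, such that
$$
\|(\operatorname{div}J_\eta v)_-\|_\infty\le(1+C\eta)\|(\operatorname{div}v)_-\|_\infty+C\eta^{1-d/\kappa}\|v\|_{1,\kappa}. \tag{5}
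$$
To construct them, take a partition of unity $\chi_i\ge0$ near $\bar\Omega$, subordinate to Lipschitz charts. Translate each zero-extended $\chi_iv$ inward by $\eta$, mollify at scale $c\eta$, and sum. The terms $\chi_i\operatorname{div}v$ give the first part of (5). The terms $v\cdot\nabla\chi_i$ give the second, since they sum to zero and are Hölder continuous.

Using $J_\eta$ and mollification in time, a momentum equation with flux in $L^s(Q)$ may be tested with any $\Phi\in L^\infty W_0^{1,\kappa}$ that has $\partial_t\Phi\in L^1L^{2\gamma'}$ and compact support in time.

**Freezing the velocity.** Suppose the continuity equation holds and $\partial_tm+\operatorname{div}(m\otimes u)=\operatorname{div}\mathbb T$. For time-independent $w\in W_0^{1,\infty}$ and $\phi\in C^1(\bar\Omega)$, testing the two equations gives
$$
\frac d{dt}\int\phi\big(m\cdot w-\tfrac12\rho|w|^2\big)
=\int\Big[\phi\rho(u\cdot\nabla w)\cdot(u-w)+\big(m\cdot w-\tfrac12\rho|w|^2\big)u\cdot\nabla\phi-\mathbb T:\nabla(\phi w)\Big]. \tag{6}
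$$
Note that $m\cdot w-\frac12\rho|w|^2=\frac12\rho|u|^2-\frac12\rho|u-w|^2$.

## 3. Approximate solutions

Put $S_\delta(A)=S(A)+\delta|A|^{\kappa-2}A$.

**Proposition 3.** *Let $\delta,\varepsilon\in(0,1]$, $0<\rho_0\in C^\infty(\bar\Omega)$ and $u_0\in C_c^\infty(\Omega)$. There exist:*

- *a function $a\ge0$ with $\|a\|_{L^s(0,T)}\le\varepsilon^{1/\kappa}E_0^{1/s}$;*
- *a measure $\Lambda\ge0$ on $\bar Q$ whose time marginal is at most $a\,dt$;*
- *a weak solution $\rho\in L^\infty(Q)$, $u\in L^\kappa W_0^{1,\kappa}$ for the stress $S_\delta$, with pressure $\rho^\gamma+\Lambda$ in the momentum equation.*

*Moreover, for $0\le\phi\in C^1(\bar\Omega)$, in $\mathcal D'(0,T)$,*
$$
\frac d{dt}\int\phi E+\int\phi S_\delta(\nabla u):\nabla u\le\int\big((E+\rho^\gamma)u-S_\delta(\nabla u)^\top u\big)\cdot\nabla\phi+a\|u\|_\infty\|\nabla\phi\|_\infty. \tag{7}
$$

*Proof.* **Galerkin scheme.** Take increasing finite-dimensional spaces $X_n\subset C_c^\infty(\Omega)^d$ that contain $u_0$ and whose union is $C^1$-dense in $C_c^\infty(\Omega)^d$. Set
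$$
\Psi_n(v)=\langle(\operatorname{div}v)_-^{j_n}\rangle^{1/j_n},\qquad
\Lambda_n(v)=\varepsilon|\Omega|^{-1}\Psi_n(v)^{\kappa-j_n}(\operatorname{div}v)_-^{j_n-1},
$$
with $\Lambda_n(v)=0$ if $\Psi_n(v)=0$. Functions in $\operatorname{div}X_n$ have mean zero. So, by Dini's theorem on the unit sphere of this space, we can choose $j_n\ge2$ such that $\|(\operatorname{div}v)_-\|_\infty\le(1+1/n)\Psi_n(v)$ on $X_n$. Also
$$
\int\Lambda_n(v)\operatorname{div}v=-\varepsilon\Psi_n(v)^\kappa,\qquad \int\Lambda_n(v)\le\varepsilon\Psi_n(v)^{\kappa-1}.
$$

We seek $u_n\in C([0,T];X_n)$ with $u_n(0)=u_0$. The density $\rho_n$ solves the continuity equation by characteristics. The momentum equation, with pressure $\rho_n^\gamma+\Lambda_n(u_n)$, is tested against $X_n$. Schauder's theorem gives a local solution. With $\psi_n=\Psi_n(u_n)$,
$$
\frac d{dt}\int E_n+\int S_\delta(\nabla u_n):\nabla u_n+\varepsilon\psi_n^\kappa=0.
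$$
For fixed $n$ this bounds $u_n$ in $L^\kappa C^1$. Hence $\rho_n$ is bounded below, $u_n$ is bounded in $L^\infty X_n$, and the solution is global. Moreover $\rho_n\le\|\rho_0\|_\infty\exp(2\int_0^T\psi_n)$, which is bounded uniformly in $n$.

**The limit.** Along a subsequence, $\rho_n\to\rho$ and $m_n\to\rho u$ in $C_wL^2$. The sequences
$$u_n,\quad \rho_n^\gamma,\quad S_\delta(\nabla u_n),\quad \psi_n,\quad \varepsilon\psi_n^{\kappa-1},\quad \Lambda_n(u_n)$$
have weak limits $u,\bar p,\bar S,\psi,a,\Lambda$. The bounds on $a$ and $\Lambda$ follow, and $\|(\operatorname{div}u)_-\|_\infty\le\psi$. By (T5) the equations hold with total stress $\bar S-(\bar p+\Lambda)I$. By (T3), equation (2) holds for every $b\in C^1$.

Let $\mu\ge0$ be the limit, as a measure in time, of $\int(S_\delta(\nabla u_n)-S_\delta(\nabla u)):\nabla(u_n-u)$. Since $\psi_n^\kappa\ge\psi_n^{\kappa-1}\psi+\psi^{\kappa-1}(\psi_n-\psi)$, the energy identity gives
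$$
\frac d{dt}\int\Big(\tfrac12\rho|u|^2+\frac{\bar p}{\gamma-1}\Big)+\int\bar S:\nabla u+\mu+a\psi\le0. \tag{8}
$$

For $0\le\phi\le1$ we claim that
$$
\frac d{dt}\int\tfrac12\phi\rho|u|^2\ge\int\tfrac12\rho|u|^2u\cdot\nabla\phi-\int(\bar S-\bar pI):\nabla(\phi u)-a\psi-a\|u\|_\infty\|\nabla\phi\|_\infty. \tag{9}
$$
Integrate (6) over $(t,t+h)$ with $w=J_\eta u(t)$, and let $\eta\to0$. The left side becomes at most the increment of $\int\frac12\phi\rho|u|^2$. By (5), the contribution of $\Lambda$ is at least
$$-\big(\psi(t)+\|u(t)\|_\infty\|\nabla\phi\|_\infty\big)\int_t^{t+h}a.$$
Divide by $h$ and let $h\to0$. All terms on the right converge in $L^1_{\rm loc}(0,T)$ by continuity of translations, because $\rho$ is bounded and $\kappa>3\geq d$. This proves (9).

**Identification.** The function $\Delta(t)=\int(\bar p-\rho^\gamma)/(\gamma-1)$ is nonnegative. By the renormalized equations for $\rho_n$ and $\rho$, it is continuous and $\Delta(0)=0$. Combining (8), (9) with $\phi=1$, and (2) with $b=P$, we get
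$$
\Delta'+\mu\le-\int(\bar p-\rho^\gamma)\operatorname{div}u\le(\gamma-1)\psi\Delta.
$$
Thus $\Delta=0$, and $\mu=0$ on $(0,T)$. So $\bar p=\rho^\gamma$, and Minty's argument gives $\bar S=S_\delta(\nabla u)$. The energy inequality passes to the limit.

Finally, add (9) and the equation for $P(\rho)$, both with weight $1-\phi$, and subtract the result from (8). This gives (7) for $0\le\phi\le1$. The general case follows by scaling. ∎

**Lemma 4.** *Let $\mathcal E=1+\rho^\gamma+\rho|u|^2$. Under (3) or (4), these solutions satisfy $\iint_Q\mathcal E^s\le C$. The constant is independent of $\delta$ and $\varepsilon$, and depends on the data only through an upper bound for $E_0$.*

*Proof.* Put $x(t)=\int\mathcal E^s$ and $X=\int_0^Tx$. Then $X$ is finite, since $2s<\kappa$. The energy bounds $\mathcal E$ in $L^\infty L^1$, $u$ in $L^rW^{1,r}$, and $S_\delta(\nabla u)$ in $L^s(Q)$. By interpolation,
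$$
\|\mathcal E\|_\tau\le Cx^{(1-1/\tau)/\theta}\qquad(1\le\tau\le s). \tag{10}
$$
Let $1/\alpha=1/\kappa+1/q$. We claim that
$$
\|m\|_{\alpha'}\le Cx^{1/r'-1/\kappa}. \tag{11}
$$
Under (4), the left side is bounded and $x\ge|\Omega|$. Under (3), we have $|m|\le\mathcal E^{1-1/(2\gamma')}\le\mathcal E^{1-\theta}$. Since $q\theta=r'$, the number $\tau=(1-\theta)\alpha'$ satisfies
$$(1-\theta)(1-1/\tau)/\theta=1/r'-1/\kappa>0.$$
Also $\tau\le s$, because $q\ge\kappa$. So (10) gives (11).

Let $b=(1+\rho^\gamma)^\theta$ and $\varphi=\mathcal Bb$. Then
$$\partial_t\varphi=-\mathcal B\operatorname{div}(bu)+\mathcal B\big((b-\rho b')\operatorname{div}u\big),\qquad |b-\rho b'|\le Cb.$$
Use (T2), the inequality $1/\kappa+1/r<1$, and Sobolev embedding. They give
$$
\|D_t\varphi\|_\alpha\le C\|u\|_{1,r}\|b\|_\kappa\le C\|u\|_{1,r}x^{1/\kappa},\qquad \|\varphi\|_{2\gamma'}\le C\|b\|_{1/\theta}\le C.
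$$
Test the momentum equation with $\zeta J_\eta\varphi$, where $\zeta\in C_c^1(0,T)$, $0\le\zeta\uparrow1$ and $\int|\zeta'|\le2$. Since $\operatorname{div}\varphi\ge-\langle b\rangle\ge-C$, inequality (5) bounds the $\Lambda$ term below by $-C\int a$ as $\eta\to0$. Hence
$$
\iint\rho^\gamma b\le C+CX^{1/\kappa}+C\int_0^T\|u\|_{1,r}\,x^{1/r'}\le C+CX^{1/r'}.
$$
Also $\iint\rho|u|^2\mathcal E^\theta\le\int_0^T\|m\|_{\alpha'}\|u\|_q\,x^{1/\kappa}\le CX^{1/r'}$. Therefore $X\le C+CX^{1/r'}$, which bounds $X$. ∎

## 4. Weak limits

An **approximating sequence** is a sequence of weak solutions $(\rho_n,u_n)$ for the stresses $S_{\delta_n}$, with $\delta_n\to0$, such that:

- the pressure is $\rho_n^\gamma+\Lambda_n$, where $\Lambda_n\ge0$ has time marginal at most $a_n\,dt$ and $a_n\to0$ in $L^s$;
- $\rho_{0,n}\to\rho_0$ in $L^\gamma$, and $\sqrt{\rho_{0,n}}\,u_{0,n}\to\sqrt{\rho_0}\,u_0$ in $L^2$;
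- $\mathcal E_n$ is bounded in $L^s(Q)$.

Write $p_n=\rho_n^\gamma$, $S_n=S(\nabla u_n)$ and $R_n=\delta_n|\nabla u_n|^{\kappa-2}\nabla u_n$. Then $R_n\to0$ in $L^s(Q)$. Along a subsequence, $u_n\rightharpoonup u$ in $L^rW_0^{1,r}$, and $(\rho_n,\nabla u_n)$ generates a Young measure.

We regard this measure as the law, at each $(t,x)$, of random variables $(\varrho,\mathsf A)$. A bar denotes expectation. Put
$$
\mathsf p=\varrho^\gamma,\qquad \mathsf d=\operatorname{tr}\mathsf A,\qquad \rho=\bar\varrho,\qquad \bar p=\overline{\mathsf p},\qquad \bar S=\overline{S(\mathsf A)},\qquad \bar b=\overline{b(\varrho)}.
$$
The equations and (T5) give $m_n\to m=\rho u$ in $C_wL^{(2\gamma')'}$, and $b(\rho_n)\to\bar b$ in $C_wL^\gamma$ for $b\in\mathscr R$. They also give $m_n\otimes u_n\rightharpoonup m\otimes u$ in $L^s(Q)$. Thus
$$
\partial_tm+\operatorname{div}(m\otimes u)+\nabla\bar p=\operatorname{div}\bar S, \tag{12}
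$$
$$
\partial_t\bar b+\operatorname{div}(\bar bu)=\overline{(b-\varrho b')\mathsf d},\qquad \bar b(0)=b(\rho_0). \tag{13}
$$
Define the dissipation defect
$$
\mathcal D=\overline{S(\mathsf A):\mathsf A}-\bar S:\nabla u=\overline{(S(\mathsf A)-S(\nabla u)):(\mathsf A-\nabla u)}\ge0.
$$
It suffices to prove that $\varrho=\rho$ almost surely and that $\bar S=S(\nabla u)$. Then (12) and (13) are the required equations. The energy inequality follows from lower semicontinuity and $\mathcal D\ge0$.

## 5. A criterion for compactness of the density

This section applies to any approximating sequence, under (3) or (4).

**Lemma 5.** *Let $\mathcal K$ be a Fourier multiplier from real scalar functions to real vector fields, with symbol smooth off the origin and homogeneous of degree $-1$. Assume that $\mathcal K=\nabla\Delta^{-1}$ or that $\Lambda_n=0$. For bounded $b\in\mathscr R$, put $\beta_n=b(\rho_n)-\bar b$. Then, for $\zeta\in C_c^\infty(0,T)$ and $\phi\in C_c^\infty(\Omega)$,*
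$$
\iint_Q\zeta\,(p_nI-S_n):\nabla\mathcal K(\phi\beta_n)\to0.
$$

*Proof.* We have $\beta_n\to0$ in $C_wL^j$ for all $j<\infty$. So compact operators send $\beta_n(t)$ to zero in norm, uniformly in $t$.

Take $\chi\in C_c^\infty(\Omega)$ equal to one near $\operatorname{supp}\phi$. Uniformly in time, $\mathcal K(\phi\beta_n)\to0$ in $C(\bar\Omega)$ and $(1-\chi)\mathcal K(\phi\beta_n)\to0$ in $C^1(\bar\Omega)$.

Test the $n$th momentum equation with $\zeta\chi\mathcal K(\phi\beta_n)$. The $R_n$ term tends to zero. So does the $\Lambda_n$ term, because for $\mathcal K=\nabla\Delta^{-1}$ the test function and its mollifications have uniformly bounded divergence. It remains to show that
$$\iint\zeta\chi\, m_n\cdot(\partial_t+u_n\cdot\nabla)\mathcal K(\phi\beta_n)\to0.$$
By (2) and (13), with summation over $i$,
$$
(\partial_t+u_n\cdot\nabla)\mathcal K(\phi\beta_n)=[u_n^i,\partial_i\mathcal K](\phi\beta_n)-\partial_i\mathcal K\big(\phi\bar b(u_n^i-u^i)\big)+\mathcal Kg_n,
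$$
where $g_n\rightharpoonup0$ in $L^r(Q)$.

For smooth $v$, the commutator $[v,\partial_i\mathcal K]$ has a weakly singular kernel and is compact. For general $v$, we have $\|[v,\partial_i\mathcal K](\phi\beta_n)\|_{2\gamma'}\le C\|v\|_q$. Since $W^{1,r}\Subset L^q$, the first term therefore has $L^{2\gamma'}$ norm $o(1)\|u_n\|_{1,r}$, uniformly in time.

The maps $v\mapsto\partial_i\mathcal K(\phi\bar b(t)v)$ on $W^{1,r}$, and $\mathcal K$ on $L^r$, are compact into $L^{2\gamma'}(\Omega)$. Also $m_n(t)\rightharpoonup m(t)$ for every $t$. By dominated convergence we may replace $m_n$ by $m$ in the last two terms. They then tend to zero by weak convergence. ∎

**Lemma 6.** *We have $\iint_Q\overline{|\mathsf p-\bar p|^{r'}}<\infty$. In particular*
$$
\mathcal C:=\operatorname{Cov}(\mathsf p,\mathsf d)=\overline{\mathsf p\mathsf d}-\bar p\operatorname{div}u\in L^1(Q).
$$

*Proof.* The sequence $\Sigma_n=\partial_i\partial_j\Delta^{-1}(1_\Omega S_{n,ij})$ is bounded in $L^{r'}(Q)$. Lemma 5 gives $\iint\zeta\phi\beta_n(p_n-\Sigma_n)\to0$.

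Let $(\varrho,\mathsf s)$ have the joint Young measure of a subsequence of $(\rho_n,\Sigma_n)$. Almost everywhere,
$$\overline{b(\varrho)(\mathsf p-\bar p)}=\overline{b(\varrho)(\mathsf s-\bar{\mathsf s})}$$
for all $b$ in a countable uniformly dense subset of $C_c^1([0,\infty))$. So $\mathsf p-\bar p$ is the conditional expectation of $\mathsf s-\bar{\mathsf s}$ given $\varrho$. Jensen's inequality completes the proof. ∎

**Lemma 7.** *If $\mathcal C\ge0$ a.e. in $Q$, then $\varrho=\rho$ almost surely, a.e. in $Q$.*

*Proof.* Let
$$b=b_k=\frac{k\mathsf p}{k+\mathsf p},\qquad f=\varrho b'-b=\gamma b(1-b/k)-b,\qquad B(z)=(z+\eta)^{1/\gamma}.$$
Apply (T3) to (13), and subtract (13) written for the function $B\circ b$. The initial values cancel, and we obtain
$$
\int\big(B(\bar b)-\overline{B(b)}\big)(t)=\int_0^t\!\!\int\Big[\overline{(\Xi-\xi(b))\mathsf d}-B'(\bar b)\operatorname{Cov}(f,\mathsf d)\Big],
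$$
where
$$
\xi(z)=(z+\eta)^{1/\gamma-1}(\eta+z^2/k),\qquad \Xi=\xi(\bar b)+(\bar b+\eta)^{1/\gamma-1}\operatorname{Var}(b)/k.
$$

Put $\mathsf y=|\mathsf p-\bar p|+\overline{|\mathsf p-\bar p|}$. Since $b$ is a $1$-Lipschitz function of $\mathsf p$ with values in $[0,k]$,
$$|b-\bar b|\le\mathsf y,\qquad \operatorname{Var}(b)/k\le2\mathsf y,\qquad |f-\bar f|\le C\mathsf y.$$
On $[0,k]$ we have $|\xi'|\le3\eta^{1/\gamma-1}$. Hence $|\Xi-\xi(b)|\le C_\eta\mathsf y$, uniformly in $k$.

By Lemma 6, $\overline{\mathsf y|\mathsf d|}\in L^1(Q)$, so dominated convergence applies as $k\to\infty$. The limits of $\Xi$ and $\xi(b)$ both lie in $[0,\eta^{1/\gamma}]$, and $\operatorname{Cov}(f,\mathsf d)\to(\gamma-1)\mathcal C\ge0$. Therefore
$$
\int\big(B(\bar p)-\overline{B(\mathsf p)}\big)(t)\le\eta^{1/\gamma}\iint_Q\overline{|\mathsf d|}.
$$
Letting $\eta\to0$ gives $\int(\bar p^{1/\gamma}-\rho)(t)\le0$. So equality holds in Jensen's inequality $\overline{\varrho^\gamma}\ge\rho^\gamma$, and $\varrho=\rho$. ∎

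## 6. The slice inequality

In Sections 6 and 7 we assume (3). Approximate the data by smooth data, and apply Proposition 3 with $\delta_n\to0$ and $\varepsilon_n=\delta_n^2$. By Lemma 4 this gives an approximating sequence. From now on,
$$
E=\tfrac12\rho|u|^2+\frac{\bar p}{\gamma-1},\qquad H=(E+\bar p)u-\bar S^\top u.
$$

### 6.1 The limiting local energy inequality

On the set of times where $\|u(t)\|_{1,r}\le M$, expanding the square and using (T5) gives $\iint\rho_n|u_n-u|^2\to0$. Hence
$$
\int\rho_n|u_n-u|^2\,dx\to0\quad\text{in measure on }(0,T). \tag{14}
$$

By (10), $\mathcal E_n$ is bounded in $L^{r'\tilde q/q}L^{\tilde q'}$ for every $\tilde q\ge q$. Taking $\tilde q$ slightly larger than $q$ shows that $\mathcal E_n(|u_n|+|u|)$ is bounded in $L^j(Q)$ for some $j>1$. By (14), $(E_n+p_n)|u_n-u|\to0$ in measure, and so in $L^1(Q)$. Thus $(E_n+p_n)u_n\rightharpoonup(E+\bar p)u$. Also
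$$\int_0^Ta_n\|u_n\|_\infty\le C(\varepsilon_n/\delta_n)^{1/\kappa}\to0.$$

The velocities need not converge strongly in the vacuum, so the viscous flux may have a defect. Along a subsequence, define finite measures on $\bar Q$ by the weak-$*$ limits
$$
\mathcal F=\lim\big(|S_n||u_n-u|+|R_n||u_n|\big),\qquad
\mathcal M=\lim\big(|S_n|^{r'}+|\nabla(u_n-u)|^r+\delta_n|\nabla u_n|^\kappa\big).
$$
Passing to the limit in (7) gives, for $0\le\phi\in C^1(\bar\Omega)$,
$$
\frac d{dt}\int\phi E+\int\phi(\bar S:\nabla u+\mathcal D)\le\int H\cdot\nabla\phi+\int_{\bar\Omega}|\nabla\phi|\,\mathcal F(\cdot,dx). \tag{15}
$$
In particular, $\int E$ is essentially nonincreasing.

For a.e. $t$, the measures $h^{-1}\mathcal F([t,t+h]\times\cdot)$ converge weakly-$*$ to a finite measure $\mathcal F_t$ as $h\to0$. This follows by Lebesgue differentiation against a countable dense subset of $C(\bar\Omega)$. Define $\mathcal M_t$ in the same way.

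We shall prove the following two statements.

**Proposition 8.** *For a.e. $t$, $\int\overline{\mathsf p^{r'}}(t)<\infty$.*

**Proposition 9 (slice inequality).** *For a.e. $t$ and all $0\le\phi\in C^1(\bar\Omega)$,*
$$
\int\phi\,(\mathcal D-\mathcal C)(t)\le\int_{\bar\Omega}|\nabla\phi|\,d\mathcal F_t.
$$

### 6.2 Estimates after a good time

Suppose that $\int\overline{\mathsf p^\sigma}(t)<\infty$ for a.e. $t$, for some $\sigma\in[1,r']$. This is true for $\sigma=1$. Put
$$
N(t)=1+\|u(t)\|_{1,r}+\Big(\int\overline{|\mathsf A|^r}\Big)^{1/r}\in L^r(0,T).
$$

We discard a null set of times. The remaining times are Lebesgue points of $t\mapsto E(t)\in L^1(\Omega)$. At these times, the weakly continuous representatives of $m$, and of the countably many $\bar b$ used below, agree with their pointwise definitions.

Call a remaining time $t_0<T-1/M$ **$M$-good** if
$$
\int\overline{\mathsf p^\sigma}(t_0)\le M,\qquad N(t_0)\le M,\qquad \sup_{0<h<1/M}\frac1h\int_{t_0}^{t_0+h}N^r\le M.
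$$
Almost every time is $M$-good for some $M$. Constants below may depend on $M$, but not on the good time $t_0$ or on $k$.

For large $k\in2^{\mathbb N}$ put
$$
V=k^{-\sigma},\qquad h=V^{1/r},\qquad \Pi=kV/h=k^{1-\sigma/r'}\ge1,\qquad J=(t_0,t_0+h).
$$
Define $\lambda\in(1,\gamma)$ by $1/\lambda=1-2/q$, and put $\epsilon_0=1/(2\gamma')-r'/q$. By (3), $\epsilon_0>0$. Since $\sigma\le r'$,
$$
k^{1/\gamma}V^{1/\lambda}\le k^{-2\epsilon_0}\,kV. \tag{16}
$$

Let $w$ be the truncation (T4) of $u(t_0)$ with this $h$, and put $W=|w|+|\nabla w|$. Let $P_k\in\mathscr R$ equal $P$ on $[0,k^{1/\gamma}]$ and be affine beyond. Then
$$\varrho P_k'-P_k=T_k:=\min(\mathsf p,k).$$
Split $\rho=\rho_1+\rho_2$, where $\rho_1=\overline{\varrho1_{\mathsf p\le k}}\le k^{1/\gamma}$. Define
$$
R(t)=\int\Big(\tfrac12\rho|u-w|^2+\overline{P-P_k}\Big),\qquad
L_\phi(t)=\int\phi\Big(m\cdot w-\tfrac12\rho|w|^2+\overline{P_k}\Big).
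$$
The two bracketed densities add up to $E$, and the first is nonnegative. By (6), (12) and (13),
$$
\begin{aligned}
L_\phi'={}&\int\phi\Big[\rho(u\cdot\nabla w)\cdot(u-w)-\bar S:\nabla w+\bar p\operatorname{div}w-\overline{T_k\mathsf d}\Big]\\
&+\int\Big[\big(m\cdot w-\tfrac12\rho|w|^2+\overline{P_k}\big)u-\bar S^\top w+\bar pw\Big]\cdot\nabla\phi.
\end{aligned} \tag{17}
$$

**Lemma 10.** *For each good $t_0$, $R(t_0)=o(kV)$ as $k\to\infty$. For a.e. $t\in J$,*
$$
\int\overline{1_{\mathsf p>k}}\le CV,\qquad \int\overline{T_k^{r'}}\le C\Pi^{r'}, \tag{18}
$$
$$
R+\|\rho_2\|_\gamma^\gamma\le CkV,\qquad \|\rho W\|_\lambda+\int\bar pW\le C\Pi. \tag{19}
$$

*Proof.* **Proof of (18).** The function $b=(k\mathsf p/(k+\mathsf p))^\sigma$ is comparable to $T_k^\sigma$. It satisfies $b\le1/V$ and $|\varrho b'|\le Cb$. By (13), $y=1+\int\bar b$ obeys
$$
y'\le CN\Big(\int\overline{b^{r'}}\Big)^{1/r'}\le CNy/h.
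$$
Gronwall's lemma gives $\int\overline{T_k^\sigma}\le C$ on $J$, which implies (18).

**Bounds in terms of $R$.** Put $Y=1+R/(kV)$. Since $P-P_k\ge c\,\mathsf p$ for $\mathsf p\ge2k$, (18) gives
$$
\int\overline{\mathsf p1_{\mathsf p>k}}\le CkVY,\qquad\text{hence}\qquad \|\rho_2\|_j\le Ck^{1/\gamma}(VY)^{1/j}\quad(1\le j\le\gamma). \tag{20}
$$
With (16), (18), $W\le C/h$ and $\|W\|_r\le C$, this yields $\|\rho_2W\|_\lambda+\int\bar pW\le C\Pi Y$.

The function $g=\rho_1^{\gamma\sigma}+W^r$ satisfies $\int g\le C$ and $g\le C/V$. Also $\rho_1W\le g^e$ with $e=1/(\gamma\sigma)+1/r$, and $V^{-e}=k^{1/\gamma}/h$. By (16),
$$
\|\rho_1W\|_\lambda\le C\max\{1,V^{1/\lambda-e}\}\le C\Pi.
$$

The convective term in (17) is at most $CR/h+\|\rho W\|_\lambda\|w\|_q\|u-w\|_q$. Altogether, $|L_1'|\le C\Pi N^rY$. Since $R=\int E-L_1$ and $\int E(t)\le\int E(t_0)$,
$$
Y(t)\le Y(t_0)+\frac Ch\int_{t_0}^tN^rY. \tag{21}
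$$

**The value at $t_0$.** At $t_0$ we have
$$\int\overline{\mathsf p1_{\mathsf p>k}}\le kV\int\overline{\mathsf p^\sigma1_{\mathsf p>k}}.$$
This is at most $MkV$, and it is $o(kV)$. It controls $\int\overline{P-P_k}$, and gives (20) at $t_0$ with $Y$ replaced by $1$. By (T4) and (16),
$$
\int\rho|u-w|^2(t_0)\le\|u-w\|_q^2\big(k^{1/\gamma}|\{w\ne u\}|^{1/\lambda}+\|\rho_2\|_\lambda\big)\le Ck^{-2\epsilon_0}kV.
$$
So $Y(t_0)\le C$ and $R(t_0)=o(kV)$. Gronwall's lemma in (21) gives $Y\le C$ on $J$, which proves (19). ∎

### 6.3 Proof of Proposition 8

We improve $\sigma$ by a fixed amount. Take a smooth $\chi$ with $1_{[2,\infty)}\le\chi\le1_{(1,\infty)}$. Put $b=\chi(\mathsf p/k)$ and $\varphi=\mathcal B\bar b$. By (13),
$$\partial_t\varphi=-\mathcal B\operatorname{div}(\bar bu)+\mathcal Bg,\qquad g=\overline{(b-\varrho b')\mathsf d}.$$
By (18) and Hölder's inequality, on $J$,
$$
\|\bar b\|_j\le CV^{1/j}\quad(j\ge1),\qquad \|g\|_j\le CNV^{1/j-1/r}\quad(1\le j\le r).
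$$

**Bounds for the test function.** Let $j\in\{2,2\gamma'\}$, and put $1/\hat\jmath=1/j+1/r-1/q$. Then $1<\hat\jmath<r$ and $W^{1,\hat\jmath}\subset L^j$. Use this embedding for $\varphi$ and $\mathcal Bg$, and use $\|u\|_q\le CN$ for the two terms containing $u$. We obtain
$$
\|\varphi\|_j\le ChV^{1/j-1/q},\qquad \|D_t\varphi\|_j\le CNV^{1/j-1/q}.
$$
For any $z$, $\int\rho|z|^2\le k^{1/\gamma}\|z\|_2^2+\|\rho_2\|_\gamma\|z\|_{2\gamma'}^2$. So (16) and (19) give
$$
h^{-1}\|\sqrt\rho\,\varphi\|_2+N^{-1}\|\sqrt\rho\,D_t\varphi\|_2\le Ck^{-\epsilon_0}(kV)^{1/2}. \tag{22}
$$
Fix $j_1\in(1,r)$ with $W^{1,j_1}\subset L^q$, and put $\epsilon=\min\{\epsilon_0,1/j_1-1/r\}$. This number does not depend on $\sigma$. We have
$$
\|\varphi\|_q\le CV^{1/j_1}\le Chk^{-\epsilon}. \tag{23}
$$

**The pressure estimate on $J$.** Let $\zeta\in C_c^1(J)$, with $0\le\zeta\le1$ and $\int|\zeta'|\le2$. Test (12) with $\zeta\varphi$ and the continuity equation with $\zeta\varphi\cdot w$. Subtracting gives
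$$
\iint\zeta\bar p\,\bar b=\iint\zeta\Sigma\bar b-\iint\rho(u-w)\cdot D_t(\zeta\varphi)+\iint\zeta\rho(u\cdot\nabla w)\cdot\varphi,
$$
where $\Sigma=(\nabla\mathcal B)^*\bar S+\langle\bar p\rangle\in L^{r'}(Q)$.

In the last integral write $u=(u-w)+w$. The terms containing $u-w$ are at most $ChkVk^{-\epsilon_0}$, by Cauchy–Schwarz, (19) and (22). The remaining term is at most
$$\int_J\|\rho W\|_\lambda\|w\|_q\|\varphi\|_q\le ChkVk^{-\epsilon},$$
by (19) and (23).

Put $\mathsf z=|\mathsf p-\bar p|+|\Sigma|$. By Lemma 6, $\iint_Q\overline{\mathsf z^{r'}}<\infty$. Letting $\zeta\uparrow1$, we find
$$
\int_J\!\int\overline{\mathsf pb}\le\int_J\!\int\overline{\mathsf zb}+Chk^{1-\sigma-\epsilon}.
$$
Since $\mathsf zb\le\frac12\mathsf pb+\mathsf z1_{\mathsf z>k/2}$, this implies
$$
\int_J\!\int\overline{\mathsf p1_{\mathsf p\ge2k}}\le2\int_J\!\int\overline{\mathsf z1_{\mathsf z>k/2}}+Chk^{1-\sigma-\epsilon}.
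$$

**Summation.** Let $G$ be a compact set of $M$-good times. Cover $G$ by disjoint intervals $[t_i,t_i+h)$, each time choosing $t_i$ to be the first uncovered point of $G$. Summing over these intervals gives
$$
\int_G\!\int\overline{\mathsf p1_{\mathsf p\ge2k}}\le2\iint_Q\overline{\mathsf z1_{\mathsf z>k/2}}+Ck^{1-\sigma-\epsilon}.
$$
Let $\tilde\sigma=\min\{\sigma+\epsilon/2,r'\}$. Multiply by $k^{\tilde\sigma-1}$ and sum over large dyadic $k$. This gives
$$\int_G\!\int\overline{\mathsf p^{\tilde\sigma}}\le C+C\iint_Q\overline{\mathsf z^{\tilde\sigma}}<\infty.$$
Such sets $G$ exhaust $(0,T)$ up to a null set. So the hypothesis of §6.2 holds with $\tilde\sigma$ in place of $\sigma$. Starting from $\sigma=1$, we reach $r'$ in finitely many steps. ∎

### 6.4 Proof of Proposition 9

Now take $\sigma=r'$, so that $kV=h$ and $\Pi=1$. Put $\Gamma(t)=N^r+\int E|u|$, which belongs to $L^1(0,T)$. By Lemma 10,
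$$
|L_\phi'|\le C_\phi\Gamma\quad\text{a.e. on }J. \tag{24}
$$
For the second line of (17), we used $\overline{P_k}\le E$, Young's inequality, and $\int\rho|w|^3\le\|\rho W\|_\lambda\|w\|_q^2\le C$.

By Proposition 8 and the theorems of Lusin and Egorov, $(0,T)$ is exhausted up to a null set by compact sets $G$ of $M$-good times with two properties:

- the restrictions to $G$ of $u\in W^{1,r}$, $\rho\in L^{\gamma r'}$, $\bar S\in L^{r'}$, $\bar p\in L^{r'}$ and $\overline{\mathsf p\mathsf d}\in L^1$ are continuous in time;
- $\overline{T_k\mathsf d}\to\overline{\mathsf p\mathsf d}$ in $L^1$ and $\overline{P_k}\to\bar p/(\gamma-1)$ in $L^{r'}$, uniformly on $G$.

For a.e. $t_0\in G$, Lebesgue differentiation gives $\int_{J\setminus G}\Gamma=o(h)$. Fix such a $t_0$. We may assume that $\mathcal F_{t_0}$ exists, and that $t_0$ is a Lebesgue point in $L^1(\Omega)$ of $H$ and of $\bar S:\nabla u+\mathcal D$.

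As $k\to\infty$, $w\to u(t_0)$ in $W^{1,r}$. By (3),
$$\frac1{\gamma r'}+\frac2q+\frac1r<1,$$
so every term of (17) is continuous in the norms just listed. Hence, uniformly on $J\cap G$,
$$
L_\phi'\to A_\phi:=\Big[-\int\phi(\bar S:\nabla u+\mathcal C)+\int H\cdot\nabla\phi\Big](t_0).
$$
Together with (24), this gives $\int_J|L_\phi'-A_\phi|=o(h)$. Since $R(t_0)=o(h)$, for a.e. $t\in J$,
$$
\int\phi E(t)-\int\phi E(t_0)\ge L_\phi(t)-L_\phi(t_0)-\|\phi\|_\infty R(t_0)=(t-t_0)A_\phi+o(h).
$$
By (15), the same difference is at most
$$
(t-t_0)\Big[-\int\phi(\bar S:\nabla u+\mathcal D)(t_0)+\int H(t_0)\cdot\nabla\phi+\int|\nabla\phi|\,d\mathcal F_{t_0}\Big]+o(h).
$$
Choose $t\in J$ with $t-t_0>h/2$, divide by $t-t_0$, and let $k\to\infty$. ∎

## 7. Proof of Theorem 1

**Step 1: $\mathcal C\ge0$.** Where $\rho=0$, we have $\varrho=0$ almost surely, so $\mathcal C=0$.

Fix a time $t$ as in Proposition 9 at which $\mathcal M_t$ exists. Let $K$ be the open cube of side $\ell$ centred at $x_0$. Almost every $x_0\in\{\rho(t)>0\}$ is a density point of this set, is a Lebesgue point of $(\mathcal D-\mathcal C)(t)$, and satisfies $\mathcal M_t(\bar K)=O(\ell^d)$. Fix such an $x_0$. Let $\eta>0$ and $j\in\{r,\kappa\}$.

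The proportion of $K$ on which $\rho(t)=0$ tends to zero with $\ell$. So for small $\ell$, the Hölder and Sobolev–Poincaré inequalities give
$$
\|v\|_{L^j(K)}\le\tfrac12\eta\ell\|\nabla v\|_{L^j(K)}\qquad\text{whenever }v\in W^{1,j}(K)\text{ and }\rho(t)v=0. \tag{25}
$$
Fix such an $\ell$. We claim that there is $C'$ such that, for large $n$, for $\tau$ near $t$, and for all $v\in W^{1,j}(K)$,
$$
\|v\|_{L^j(K)}\le\eta\ell\|\nabla v\|_{L^j(K)}+C'\int_K\rho_n(\tau)|v|. \tag{26}
$$
Otherwise there are $n_i\to\infty$, $\tau_i\to t$ and $v_i$ with
$$\|v_i\|_{L^j(K)}=1,\qquad \eta\ell\|\nabla v_i\|_{L^j(K)}\le1,\qquad \int_K\rho_{n_i}(\tau_i)|v_i|\to0.$$
A subsequence of $v_i$ converges strongly in $L^j\cap L^{\gamma'}$, while $\rho_{n_i}(\tau_i)\rightharpoonup\rho(t)$ in $L^\gamma$. The limit contradicts (25).

Apply (26) to $u_n-u$ with $j=r$. The last term tends to zero in $L^r(0,T)$, by (14) and the bound $\int\rho_n|u_n-u|\le C(1+\|u\|_{1,r})$. Apply (26) also to $\delta_n^{1/\kappa}u_n$ with $j=\kappa$. There the last term tends to zero uniformly in time.

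The Hölder and Young inequalities now give, for small $h$,
$$
\mathcal F((t,t+h)\times K)\le\eta\ell\,\mathcal M([t,t+h]\times\bar K).
$$
Hence $\mathcal F_t(K)\le\eta\ell\,\mathcal M_t(\bar K)$.

In Proposition 9, take a rescaled bump function $\phi$ supported in $K$, with $|\nabla\phi|\le C/\ell$. Divide by $\ell^d$ and let $\ell\to0$. This gives $(\mathcal D-\mathcal C)(t,x_0)\le C_{t,x_0}\eta$. Since $\eta$ is arbitrary, $\mathcal C\ge\mathcal D\ge0$ at $(t,x_0)$.

**Step 2: the pressure.** By Lemma 7, $\varrho=\rho$. Thus $\bar p=\rho^\gamma$ and $\mathcal C=0$.

**Step 3: the stress.** Proposition 9 with $\phi=1$ now gives $\mathcal D=0$ a.e. in $Q$, including the vacuum set. So at almost every point, for every matrix $B$,
$$
(\bar S-S(B)):(\nabla u-B)=\overline{(S(\mathsf A)-S(B)):(\mathsf A-B)}\ge0.
$$
Take $B=\nabla u\pm\eta B'$ and let $\eta\to0$. This gives $\bar S=S(\nabla u)$. By the last paragraph of Section 4, $(\rho,u)$ is a weak solution. ∎

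## 8. Proof of Theorem 2

Let $d=3$, and choose exponents as in (4).

**An approximating sequence with $\Lambda_n=0$.** For $0<\delta\le1/2$, the stress $S_\delta$ satisfies (S) with exponent $\kappa>3$. Theorem 1 gives a weak solution for this stress.

In that application we may take the exponent $q$ of (3) equal to $\kappa$, because $\kappa>2\kappa'\gamma'$. The regularizing exponent is then $1+\kappa/\kappa'=\kappa$ again. So the solution is a limit of solutions from Proposition 3 with stresses $S_{\delta+\delta_n}$.

Lemma 4, under (4), bounds these in $L^s$ independently of $\delta$, and the bound passes to the limit. Letting $\delta\to0$, we obtain an approximating sequence with $\Lambda_n=0$.

Since $S$ is linear, $\bar S=S(\nabla u)$. By Lemma 7 it remains to show that $\mathcal C\ge0$.

**A nonnegative multiplier.** Define $\mathcal L(\xi)v=S(v\otimes\xi)\xi$. By (S) and scaling,
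$$\mathcal L(\xi)v\cdot v\ge c|(v\otimes\xi)^\circ|^2\ge\tfrac c2|v|^2|\xi|^2.$$
Let $\mathcal K$ have symbol $-i\mathcal L(\xi)^{-\top}\xi$. Extending $u_n$ by zero, Plancherel's theorem gives
$$\int S(\nabla u_n):\nabla\mathcal Kf=\int f\operatorname{div}u_n.$$
The operator $\mathcal A=\operatorname{div}\mathcal K$ has the positive symbol $\xi\cdot\mathcal L(\xi)^{-\top}\xi$, of degree zero. It is nonnegative on $L^2$ and bounded on $L^j$ for $1<j<\infty$.

**The sign of $\mathcal C$.** Let $b_k=k\mathsf p/(k+\mathsf p)$ and $\beta_n^k=b_k(\rho_n)-\overline{b_k}$. Take $0\le\zeta\in C_c^\infty(0,T)$ and $\psi\in C_c^\infty(\Omega)$. Lemma 5 gives
$$
\iint\zeta\psi^2\operatorname{Cov}(b_k,\mathsf d)=\lim_n\iint\zeta\,p_n\,\mathcal A(\psi^2\beta_n^k).
$$
For $l>k$, decompose
$$
p_n=\beta_n^k+(\beta_n^l-\beta_n^k)+\overline{b_l}+(p_n-b_l(\rho_n)).
$$
We treat the four contributions in order.

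1. The commutator $[\mathcal A,\psi]$ is compact on $L^2(\Omega)$. So the first contribution equals $\iint\zeta\,\psi\beta_n^k\,\mathcal A(\psi\beta_n^k)+o(1)$, and its lower limit is nonnegative.
2. We have $\operatorname{Var}b_k\le\operatorname{Var}\mathsf p$, which is integrable by Lemma 6. So the upper limit of the second, in absolute value, is at most $C(\iint\operatorname{Var}(b_l-b_k))^{1/2}$, with $C$ independent of $k$ and $l$.
3. The third tends to zero by weak convergence.
4. Fix $1<s_1<s$. The fourth is at most $C_k\sup_n\|p_n-b_l(\rho_n)\|_{L^{s_1}(Q)}$ in absolute value. This tends to zero as $l\to\infty$, since $p_n$ is bounded in $L^s(Q)$.

Letting $l\to\infty$, by dominated convergence,
$$
\iint\zeta\psi^2\operatorname{Cov}(b_k,\mathsf d)\ge-C\Big(\iint\operatorname{Var}(\mathsf p-b_k)\Big)^{1/2}.
$$
Both $b_k$ and $\mathsf p-b_k$ are $1$-Lipschitz functions of $\mathsf p$. So Lemma 6 again permits dominated convergence as $k\to\infty$. The right side tends to zero, and the left side tends to $\iint\zeta\psi^2\mathcal C$. Hence $\mathcal C\ge0$. ∎
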